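# Deterministic (Δ+1)-Coloring in Graph Streams in a Constant Number of Passes

Claude

*Autonomous unpublished manuscript*

## Abstract

A randomized semi-streaming algorithm can color a graph of maximum degree $\Delta$ with $\Delta+1$ colors in one pass. A deterministic one-pass algorithm needs $\exp(\Delta^{\Omega(1)})$ colors. It has been open how many passes make up for the lack of randomness. The best bounds were $O(\log\Delta\log\log\Delta)$ passes for $\Delta+1$ colors (Assadi, Chakrabarti, Ghosh, and Stoeckl, PODS 2023) and $O(\sqrt{\log\Delta})$ passes for $O(\Delta)$ colors (Chechik, Chen, and Zhang, ICALP 2026).

We give a deterministic semi-streaming algorithm that finds a $(\Delta+1)$-coloring in $O(1)$ passes. This determines the pass complexity of the problem up to a constant factor. The algorithm uses unrestricted computation between stream updates.

## 1 Introduction

The greedy algorithm colors any graph of maximum degree $\Delta$ with $\Delta+1$ colors. The task is much harder in the *semi-streaming* model, where the edges of an $n$-vertex graph arrive in adversarial order and only $\tilde O(n)=n\operatorname{polylog}n$ bits may be kept. Assadi, Chen, and Khanna [ACK19] solved it in one randomized pass.

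Assadi, Chen, and Sun [ACS22] showed that one deterministic pass requires $\exp(\Delta^{\Omega(1)})$ colors. They also gave deterministic algorithms using $O(\Delta^2)$ colors in two passes and $O(\Delta)$ colors in $O(\log\Delta)$ passes. Assadi, Chakrabarti, Ghosh, and Stoeckl [ACGS23] reached $\Delta+1$ colors in $O(\log\Delta\log\log\Delta)$ passes. Chechik, Chen, and Zhang [CCZ26] obtained $(1+\eta)\Delta$ colors in $O(\sqrt{\log\Delta})$ passes for constant $\eta>0$. The last two papers pose the two versions of the following question.

> *How many passes does a deterministic semi-streaming algorithm need in order to find a $(\Delta+1)$-coloring, or even an $O(\Delta)$-coloring?*

### 1.1 Our Contributions

We answer both versions, up to a constant factor.

**Theorem 1.** *There is a deterministic streaming algorithm that $(\Delta+1)$-colors every $n$-vertex graph of maximum degree $\Delta$, using $\tilde O(n)$ bits of space and $O(1)$ passes.*

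The number of passes is an absolute constant, and by [ACS22] it cannot be one. As a consequence, two parties can $(\Delta+1)$-color a shared graph deterministically with $\tilde O(n)$ communication in $O(1)$ rounds (Corollary 4.6).

The theorem is about passes and space. As in streaming lower bounds, space means the memory carried from one update to the next. The time and scratch space spent on an update are not charged, and we use exhaustive search freely. Our constants and logarithmic factors are large, so the algorithm of [ACGS23] remains better in time and space.

**Techniques.** There are three main new ingredients.

1. We store edges along a structure of high girth. Every obstruction to coloring them then correlates with a low-dimensional subspace, and later hash functions can be tested against this entire subspace.
2. We obtain repeated colors in sparse neighborhoods while checking only statistics that are linear in the edge set. The tool is a hybrid argument along walks in the stored graph.
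3. We color near-cliques of all densities at once, using backup lists that satisfy Hall's condition.

### 1.2 Related Work

We use several earlier ideas.

- Fixing a color a few digits at a time, and bounding the number of free colors by counting neighbors, come from [GK21, ACGS23].
- The use of the extra space per vertex that is available when few vertices remain is from [CCZ26], which builds on [CDP20]. Lemma 2.6 is an exact $(\Delta+1)$ version of that idea. It obtains slack from a random order, as in [FM24, AY25].
- Sparse–dense decompositions, slack from repeated colors, and matchings of non-edges are standard [MR02, ACK19]. Our pools and trials are modeled on the put-aside sets and synchronized color trials of [HKNT22].
- We also use merge-and-reduce [BCEG07, McG14], Newman's argument [New91], subspace enumeration [ABS10], Linial's cover-free families [Lin92], and the random orders behind the Caro–Wei bound.

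Randomized streaming algorithms can use fewer than $\Delta+1$ colors [AKM22, FH26]. For adversarially robust coloring, see [CGS22, ACGS23].

## 2 Preliminaries

**Notation.** We write $A_H$ for the adjacency matrix of $H$, and $\|\cdot\|$ for the Euclidean or spectral norm. The largest average degree of a subgraph is $\operatorname{mad}(H)\le\|A_H\|$. Operations on vectors are coordinatewise, and a vector used as a matrix is diagonal. The *Schur test* says that if $M$ is symmetric and nonnegative and $Mx\le\theta x$ for a positive vector $x$, then $\|M\|\le\theta$.

Auxiliary graphs may have edge multiplicities up to 4. We put $\lambda_0=\lceil\log n\rceil^{30}$. A parameter is *small* if it is $o(1)$ and at least $1/\operatorname{polylog}n$. We omit harmless rounding.

**Streams.** Every pass presents the edges in the same order. One pass determines $\Delta$. An object is *known* if it is determined by the current memory contents, even if it is too large to store. "We can" always means deterministically, in $O(1)$ passes and $\tilde O(n)$ space.

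**Negligible sets.** If $\Delta\le\log^c n$, we store the graph. So assume that $n$ is large and $\Delta>\log^cn$, where the constant $c$ is chosen last. Then each polylogarithmic factor below is smaller than each power $\Delta^{\Omega(1)}$ below.

A quantity is *negligible*, written negl, if it is at most $n\Delta^{-\Omega(1)}$. The symbols $\mathrm{err}_i$ denote nonnegative numbers with negligible sum. A subroutine may *set aside* a negligible set of vertices. These are recorded and receive arbitrary colors. To *almost color* a graph is to color it so that every monochromatic edge has an endpoint that was set aside.

**Useful Lemmas.** The following lemmas are proved in Appendix A.

**Lemma 2.1 (samples).** *Consider a stream of $\operatorname{poly}(n)$ items $e$ of $O(\log n)$ bits, with weights $p_e\ge0$ of total $W$. Let $\mathcal F$ be a known family of $[0,1]$-valued functions. One pass and $\tilde O(s)$ space suffice to estimate $\sum_e p_ef(e)$ for all $f\in\mathcal F$, with error $O\big(W\log n\sqrt{\log(2|\mathcal F|)/s}\big)$.*

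**Lemma 2.2 (models).** *Let $H$ have $N$ vertices and maximum degree at most $D$. After one pass with $\tilde O(N/\alpha^2)$ space, we know a graph $H'$, called a model of $H$, that has the same degrees and satisfies $\|A_H-A_{H'}\|\le\alpha D$. It is simple if $H$ is.*

**Lemma 2.3 (local sampling).** *Let the vertices draw independent values from known distributions of polylogarithmic support. Let the stream define $\tilde O(n)$ multisets $N_i$ of vertices, with known multiplicity bounds $\mu_i$. Let $X_i$ count the elements of $N_i$ whose value lies in a known set $I_i$. Given a small $\eta$ and a known event of probability at least $3/4$, we can find an outcome in that event with*
$$X_i\le2\,\mathbb EX_i+\eta|N_i|+O(\mu_i\log n)\quad\text{for all }i.$$

**Lemma 2.4 (block systems).** *Let $T,k\ge2$, $Tk\le Q^{1/100}$ and $g=\lfloor\log Q/(4\log(Tk))\rfloor$. There are $T$ partitions of the label set $[Q]$, each into at most $(1+Q^{-1/4})Q/k$ blocks of size at most $k$, whose label–block incidence graph has no cycle through at most $g$ labels.*

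The distance between two labels is the least number of blocks on a path joining them. Within distance $g/3$ of any root label, the system is a tree. Thus each non-root label there has one *parent block*, which contains its *parent* and its siblings. All its other blocks lead farther from the root.

**Lemma 2.5 (closed walks).** *Give each vertex a label in such a system. Let $M\ge0$ have row sums at most 1, and let its nonzero entries join labels at distance at most 2. Suppose that, for every root and every vertex $u$ within distance $g/4$ of it, the entries $M_{uv}$ that do not lead farther from the root sum to at most $\beta\le1$. Then $\operatorname{tr}M^\ell\le n(2\beta^{1/3})^\ell$ for $\ell=2\lfloor g/16\rfloor$.*

**Lemma 2.6 (completion).** *We can complete any proper partial $(\Delta+1)$-coloring whose uncolored set is negligible.*

## 3 Coloring with Spare Colors

### 3.1 High-Level Description and Techniques

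A natural plan is to hash the vertices into buckets, store the edges inside buckets, and give each bucket its own palette. A deterministic algorithm can ensure that few edges are stored. The trouble is that these edges may pile up on some set of vertices.

Section 3.2 shows how to protect $2^{\rm negl}$ prescribed sets from this. We then use block systems to arrange that only this many sets matter. Section 3.3 treats the case of many spare colors, and Section 3.4 the case of few.

### 3.2 Derandomizing Against Many Tests

An *experiment* gives each vertex a random value of polylogarithmic length. Each stream edge generates polylogarithmically many *terms*. A term has an $O(\log n)$-bit description and is a $[0,1]$-valued function of the values of one or two vertices, which it *involves*.

The experiment is *$b$-gradual* if it runs in $O(1)$ stages with the following properties.

- In each stage, the vertices form groups of size at most $b$, and the groups make independent random choices.
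- The conditional expectation of a term after a stage depends only on the earlier stages and on the choices of the groups of its vertices. It is at most $b^3$ times its value before the stage.

Hashing vertices independently into ranges of size $\Delta^{O(1)}$ is $b$-gradual for every $b=\Delta^{\Omega(1)}$: repeatedly split the remaining range into at most $b$ nearly equal parts. A vertex may have polylogarithmically many hash values, provided that each term reads only one of them.

A *test* gives every possible term a weight in $[0,1]$. A known family of tests is *simple* if some family of size $2^{\rm negl}$ approximates it to within $\Delta^{-\Omega(1)}$ in the supremum norm.

**Lemma 3.1.** *Fix a simple family of tests, and let $b=\Delta^\gamma$ for a sufficiently small constant $\gamma>0$. Consider a $b$-gradual experiment whose terms have total expectation $\tilde O(n)$. Let $Z\ge0$ be a known function of the outcome. We can find an outcome and a negligible vertex set $X$ with the following properties.*

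1. *$Z=O(\mathbb EZ)$.*
2. *For every test, the weighted sum of the terms not involving $X$ is at most the expected weighted sum of all terms, plus negl.*
3. *Suppose that, among the terms in the support of a test, those involving any one vertex always total $\tilde O(1)$. Then the weighted sum of all terms is within negl of its expectation.*

*Proof.* Include the all-ones test, and pass to an approximating family of size at most $2^{n/b^{12}}$. We fix the stages one at a time. Let $p_e$ be the current conditional expectation of term $e$.

In one pass, compute the *load* of each vertex, which is the sum of $p_e$ over the surviving terms that involve it. Add the $\tilde O(n/b)$ vertices of load above $b$ to $X$, and drop their terms.

Changing one group's choice now changes a test sum by at most $b^3$ times the group's load. The squares of these bounds total $\tilde O(nb^8)$. By McDiarmid's inequality, a test sum moves by more than $n/b$ with probability $\exp(-n/\tilde O(b^{10}))$. So, with probability at least $1/2$, no test sum moves that much and the conditional expectation of $Z$ grows by a factor of at most 4.

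There are fewer than $2^{n^3}$ streams. Hence some list of $n^3$ candidate outcomes for the stage contains such a good outcome for every stream consistent with the memory. The first such list is known.

In a second pass, apply Lemma 2.1 with weights $p_e$ and $s=n$. This estimates all test sums, before the stage and after each candidate, to within $b^3\tilde O(n)b^{-6}\le n/b$. So we can choose a candidate that meets the condition on $Z$ and moves every test sum by $O(n/b)$.

The all-ones test keeps the total at $\tilde O(n)$, so approximating the tests also costs only negl. This proves (1) and (2). In case (3), the dropped terms contribute only $\tilde O(|X|)$. ∎

We always set $X$ aside. Taking $Z$ to be an indicator enforces any known event of probability $1-o(1)$. Several functions $Z$ can be combined by normalizing and adding them. Parallel instances share one application of the lemma.

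**Neighborhood tests.** Suppose each term is located at a vertex, and let $x_v$ total the terms at $v$. Let $(N_z)$ be $O(n)$ known sets of size at most $D$, where $D\ge\sqrt\Delta$, with each vertex in $O(D)$ of them. Bounded multiplicities are allowed. For any small $\eta$, we can ensure that all but negligibly many $z$ satisfy
$$\sum_{v\in N_z}x_v\le\sum_{v\in N_z}\mathbb Ex_v+\eta D,\tag{1}$$
where the left side omits terms involving $X$.

To see this, associate with each index set $I$ the test that weights $v$ by $|\{z\in I:v\in N_z\}|/O(D)$. Sampling $I$ at rate $D^{-1/2}$ and rescaling changes these weights by $\tilde O(D^{-1/4})$, so the family is simple. Now take $I$ to be the set of violators of (1). In case (3), the matching lower bound holds too.

### 3.3 Many Spare Colors

**Lemma 3.2.** *Let $\sqrt\Delta\le D\le2\Delta$ and $\lambda_0\le\lambda\le\operatorname{polylog}n$. If $H$ has maximum degree at most $D$ and $\operatorname{mad}(H)\le D/\lambda$, we can almost color $H$ with $D/\lambda^{1/3}$ colors.*

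*Proof.* **Step 1: classes.** Put $Q=\lceil D/\lambda\rceil$. A *scale* is a power of two $C\in[\lambda^3,\Delta^{\gamma_0}]$, where $\gamma_0>0$ is a sufficiently small constant. For each scale, fix a block system on $[Q]$ with $T=2$ and $k=C^{50}$.

Under a hash function into $[Q]$, define the *congestion* of $v$ as follows. Count its neighbors with the same label. Then add, for each scale and each partition, the number of its neighbors in the same block divided by $k$. The expected congestion is $O(\lambda\log n)$.

Use Lemma 3.1 to find a hash function of total congestion $\tilde O(n)$. Put $v$ in $U_C$ for the least scale $C$ that is at least its congestion. Set aside the negligibly many vertices with no such scale. Then $|U_C|=\tilde O(n/C)$, so we can afford a model of $H[U_C]$ with $\alpha=C^{-1/2}$.

Hash each $U_C$ afresh, testing the neighborhoods of its model, and set aside the violators of (1). Split $U_C$ into classes $U_{C,C'}$ according to the new congestion. If $C'$ is not the least scale, the model has maximum degree $O(D\lambda\log n/C')\le D/\sqrt{C'}$ on this class. In that case
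$$\operatorname{mad}(H[U_{C,C'}])\le D/\sqrt{C'}+D/\sqrt C.$$
If $C'$ is the least scale, we use the hypothesis $\operatorname{mad}(H)\le D/\lambda$ instead.

Fix a class $U$, and rename $\min(C,C')$ as $C$. In both cases, $\operatorname{mad}(H[U])\le a:=\lceil2D/C^{1/3}\rceil$. Moreover, one of the two hash functions has congestion at most $C$ throughout $U$, and we use its labels from now on. We will color $U$ with $O(D/\sqrt\lambda)$ colors. This suffices, because the $O(\log^2n)$ classes can run in parallel on disjoint palettes.

**Step 2: thinning.** Orient each arriving edge of $H[U]$ away from the endpoint of smaller current out-degree. Let $V_j$ be the set of vertices of final out-degree at least $ja$. Each vertex of $V_{j+1}$ has at least $a$ out-edges into $V_j$, so $a|V_{j+1}|\le a|V_j|/2$. Thus all out-degrees are $O(a\log n)$. This orientation can be reproduced in every pass.

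A *thinning round* hashes the uncolored vertices into $\lceil D/\sqrt\lambda\rceil$ fresh colors. A vertex keeps its color unless an out-neighbor drew the same one. The expected number of such out-neighbors is $O(C^{-1/6}\log n)\le C^{-1/7}$. By Lemma 3.1, given any known family of $2^{\rm negl}$ sets $S$, constantly many rounds ensure
$$|S\cap\{\text{uncolored vertices of }U\}|\le C^{-51}|S|+{\rm negl}\quad\text{for all }S.\tag{2}$$
In both uses of (2) below, the term negl does not depend on $\gamma_0$. So we may assume that $C^{51}\cdot{\rm negl}$ is still negligible.

**Step 3: removing obstructions.** Apply (2) with $S=U$. At most $O(n)$ edges now join uncolored vertices in a common block of scale $C$. Store them.

Call a label *heavy* for $v$ if more than $k/C^{23}$ stored edges go from $v$ to that label. Each block through $v$'s label has at most $C^{24}$ labels that are heavy for $v$. A stored edge is *light* if its endpoints have different labels and neither label is heavy for the other endpoint.

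For $t\in\{1,2\}$, let $P_t$ be the adjacency matrix of the light edges within blocks of partition $t$, divided by $Ck$. Each row of $P_t$ has sum at most 1 and puts mass at most $C^{-24}$ on any one label. The same then holds for $P_t^2$.

A move of $M=P_1^2P_2^2$ leads farther from a root unless one of its two halves stays at its label or goes to the parent. Indeed, even if the first half moves to a sibling, the second half uses a non-parent block. So Lemma 2.5 applies with $\beta=4C^{-24}$.

The trace of $M^\ell$ is the sum of the $2\ell$-th powers of the singular values of $P_2P_1$. Hence at most $n(4C^{-2})^\ell=nQ^{-\Omega(1)}$ singular values exceed $C^{-3}$, with an absolute constant in the exponent. Let $\mathcal U$ be the span of the corresponding left singular vectors. The sets
$$S_y=\{v:y_v>C^{-3}/2\},\qquad y\in\mathcal U,$$
come from an arrangement of $n$ hyperplanes in $\mathcal U$. So there are $n^{O(1+\dim\mathcal U)}=2^{\rm negl}$ of them. Apply (2) to this family.

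Let $W$ be the largest set of still uncolored vertices in which every vertex has at least $k/100$ light edges of each partition. Then
$$\mathbf 1_W^{\top}P_2P_1\mathbf 1_W\ge|W|/(100C)^2\ge2|W|/C^3.$$
Let $y$ be the projection of $P_2P_1\mathbf 1_W$ onto $\mathcal U$. We have $\|y\|^2\le|W|$ and $\sum_{v\in W}y_v\ge|W|/C^3$. Therefore $|S_y|\le4C^6|W|$, and Cauchy–Schwarz gives $|W\cap S_y|\ge|W|/(4C^6)$. By (2),
$$|W|/(4C^6)\le4C^{-45}|W|+{\rm negl}.$$
So $W$ is negligible, and we set it aside.

**Step 4: coloring the rest.** By peeling, order the remaining vertices so that each $v$ has a partition $t(v)$ in which fewer than $k/100$ light edges join it to earlier vertices. Put $q=\sqrt k=C^{25}$. Give each block its own palette $\mathbb F_q^2$, and identify its labels with distinct lines of this plane.

In order, each $v$ picks a uniformly random point on its line, in its block of partition $t(v)$. It excludes the colors of its earlier neighbors, and the points on the lines of other labels that are heavy for it. We abort if more than $q/2$ points are excluded.

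Heavy labels and same-label neighbors exclude at most $C^{24}+C$ points. A neighbor with another label, for which $v$'s label is heavy, has avoided $v$'s line. Each earlier light neighbor hits this line with conditional probability at most $2/q$. By a Chernoff bound, more than $q/4$ of them do so with probability $e^{-\Omega(q)}$. Thus we abort with probability $o(1)$.

This step uses only stored edges, so we can select a successful run offline. It uses $O(Q)$ colors. ∎

We will also need colorings that are well spread.

**Corollary 3.3.** *Let $\Delta^{0.8}\le\sigma\le\Delta$, and let $H$ have maximum degree at most $\sigma/\lambda_0^2$. After setting aside negligibly many vertices, we can find lists $L(v)\subseteq[\sigma]$ of size at most $\log^2n$ such that:*

- *adjacent vertices have disjoint lists;*
- *the lists of any set of at most $\sigma/\lambda_0^3$ vertices have distinct representatives.*

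*Proof.* Run $T=\lfloor\log^2n\rfloor$ copies of Lemma 3.2 on disjoint palettes, with $D=\sigma/\lambda_0$ and $\lambda=\lambda_0$. Let $L(v)$ collect the colors of $v$. Regard every hash function, for every run, class and round, as defined on all vertices.

For a run $i$, a vertex $v$ and a color set $Y$, let $a_i(v,Y)$ be the sum of the following quantities:

- for each class and thinning round, the indicator that $v$ hashes into $Y$;
- for each class and partition, $2/q$ times the number of points of $Y$ on $v$'s line.

For uniformly random hash functions, these variables are independent over the pairs $(i,v)$. If $|Y|\le\sigma/\lambda_0^3$, each has mean $O(|Y|\log^2n/Q)\le1/2$. Hence
$$Z=\sum_{1\le|S|=|Y|\le\sigma/\lambda_0^3}\ \prod_{i}\prod_{v\in S}a_i(v,Y)$$
has expectation at most $\sum_{s\ge1}(n^22^{-T})^s=o(1)$.

Supply the conditional expectation of $Z$ to each of the $O(1)$ successive applications of Lemma 3.1. Then $Z=o(1)$ at the end. Given the hash functions, $Z$ bounds the probability that Step 4 finishes with a violation of Hall's condition. So some offline run succeeds with no violation. ∎

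### 3.4 Few Spare Colors

We now combine two samples of the graph, each compensating for the irregularities of the other. The next lemma provides the compensation. For a subspace $\mathcal U$, let $\operatorname{clip}(\mathcal U)$ consist of its vectors of norm at most $\sqrt n$, with each coordinate truncated to $[0,1]$.

**Lemma 3.4.** *Let $M,A,B$ be symmetric nonnegative matrices with row sums at most $R$, where $\log n\le R\le\operatorname{polylog}n$. Let $\eta$ be small, $\alpha=\eta/R^6$ and $\theta\in[1,2]$. Let $\mathcal U$ be spanned by the eigenvectors of $M$ whose eigenvalues exceed $\alpha$ in absolute value. Suppose that:*

- *some $m\in[1/R,R]^V$ satisfies $\|m^{-1/2}Mm^{-1/2}\|\le\theta$ and $\|m^{1/2}Am^{1/2}\|\le\theta$;*
- *$f^\top Bg\le f^\top Ag+{\rm negl}$ for all $f,g\in\operatorname{clip}(\mathcal U)$.*

*Then there are positive vectors $x,y$ such that, outside a negligible set of coordinates,*
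$$(M+\alpha I)y\le(\theta+\eta)x,\qquad(B+\alpha I)x\le(\theta+\eta)y.$$

*Proof.* Write $\hat M=M+\alpha I$, $\hat B=B+\alpha I$ and $\theta'=\theta+\eta$. Brouwer's theorem gives $x\in[1/n,1]^V$ with
$$x=\min\big(1,\ 1/n+\hat M\hat Bx/\theta'^2\big).$$
Put $y=\hat Bx/\theta'$. Both inequalities hold wherever $x_v<1$, so it suffices to show that $\|x\|^2$ is negligible.

Let $s=\hat M\hat Bx$, $t=\hat M(s/m)$ and $N=\sum_vs_v^2/m_v$. Both $s$ and $t$ lie in $[0,(2R)^4]^V$, and $\|x\|\le\|s\|+1$. Also
$$N=t^\top\hat Bx\le\theta'^{-2}\,t^\top\hat Bs+(2R)^5.$$

The matrix $\hat M$ has norm at most $2\alpha$ on $\mathcal U^\perp$. So $s$ and $t$ are within $4\alpha R(\|s\|+1)$ of their projections onto $\mathcal U$. Truncating the projections to $[0,(2R)^4]$ only brings them closer. The second hypothesis therefore gives
$$t^\top\hat Bs\le t^\top As+O(\alpha R^5)(N+1)+{\rm negl}.$$
The first hypothesis gives $t^\top As\le(\theta+\alpha R)\theta N$. Since $\theta'^2-\theta^2\ge2\eta$, it follows that $N$ is negligible. Hence so is $\|x\|^2$. ∎

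**Lemma 3.5.** *Let $H$ have maximum degree at most $2\Delta$ and $\|A_H\|\le d$, for a known $d\in[\Delta/2,2\Delta]$. For any small $\eta$, we can almost color $H$ with $(1+O(\eta))d$ colors.*

*Proof.* Put $A=A_H/d$, and set
$$\lambda=(\lambda_0/\eta)^3,\qquad\alpha_1=\eta/\lambda^6,\qquad\alpha_2=\eta(\alpha_1/2)^6.$$
Compute a model whose adjacency matrix, divided by $d$, is a matrix $A'$ with $\|A-A'\|\le\eta\alpha_1/2$. Fix a block system on $\lceil d\rceil$ labels, with $T$ a sufficiently large polylogarithm and $k=T\lceil\log n/\eta\rceil^2$.

**Drawing a sample.** Let $\mathcal U$ be a known subspace of negligible dimension. Hash the vertices to labels. Let $B^t$ be the adjacency matrix of the edges inside blocks of partition $t$, divided by $k$. Put $B=\frac1T\sum_tB^t$, so that $\mathbb EB\le A$ entrywise.

The set $\operatorname{clip}(\mathcal U)$ has a $1/n$-net of size $2^{\rm negl}$. So Lemma 3.1 finds a hash function with $f^\top Bg\le f^\top Ag+{\rm negl}$ on $\operatorname{clip}(\mathcal U)$. The sample has $\tilde O(n)$ edges, which we store.

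Let $\kappa(v)$ be the number of same-label neighbors of $v$ plus the sum of row $v$ of $B$. Its mean is at most 8. We also impose (1) on $\kappa$ over the model's neighborhoods, and set aside the violators. The vertices with $\kappa(v)>\lambda$ then induce a graph of mad $O(\Delta/\lambda)$. Color them with $\eta d$ fresh colors by Lemma 3.2, and zero their rows and columns in every $B^t$.

For each other vertex $v$, call $t$ *bad* if row $v$ of $B^t$ sums to more than $\lambda/\eta$. At most $\eta T$ indices are bad. Zero row and column $v$ of $B^t$ for these indices.

Lemma 2.5 now applies to $B/\lambda$ with $\beta=1/k+1/(\eta T)$. The two summands account for same-label edges and for the parent block. For $T$ large enough, at most
$$n(2\beta^{1/3}\lambda/\alpha_2)^\ell\le n(\log n)^{-\ell}={\rm negl}$$
eigenvalues of $B$ exceed $\alpha_2$ in absolute value. The same holds for principal submatrices of $B$.

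**Two samples.** Since $\operatorname{tr}A'^2=O(n/\Delta)$, negligibly many eigenvalues of $A'$ exceed $\alpha_1$ in absolute value. Draw a sample $B_1$ for the corresponding subspace. Apply Lemma 3.4 with $M=A'$, $B=B_1$, $R=\lambda$ and $m=1$. Set aside the exceptional vertices, and restrict all matrices to the rest.

The resulting ratio $m=y/x$ lies in $[\alpha_1/2,2/\alpha_1]^V$. The Schur test bounds both $\|m^{-1/2}B_1m^{-1/2}\|$ and $\|m^{1/2}A'm^{1/2}\|$ by $1+2\eta$. Hence $\|m^{1/2}Am^{1/2}\|\le1+3\eta$.

Draw a second sample $B_2$ for the eigenvectors of $B_1$ whose eigenvalues exceed $\alpha_2$ in absolute value. Apply Lemma 3.4 with $M=B_1$, $B=B_2$, $R=2/\alpha_1$ and this $m$. After setting aside the exceptions, we have positive vectors with
$$B_1\psi_1\le\theta\psi_2,\qquad B_2\psi_2\le\theta\psi_1,\qquad\theta=1+O(\eta).$$

**Coloring.** A *layer* is a pair $(i,t)\in\{1,2\}\times[T]$. For an uncolored vertex $v$ and a layer that is not bad for it, let
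$$\pi_v(i,t)=\frac{\psi_i(v)}{2T\,(B_i^t\psi_i)(v)}\in(0,\infty].$$
By the arithmetic–harmonic mean inequality, these numbers sum to at least
$$\frac{(1-\eta)^2}{2\theta}\left(\frac{\psi_1(v)}{\psi_2(v)}+\frac{\psi_2(v)}{\psi_1(v)}\right)\ge1-O(\eta).$$
So each $v$ can independently pick one such layer, with probabilities $p_v(i,t)\le(1+O(\eta))\pi_v(i,t)$.

Order each layer by increasing $p_v(i,t)/\psi_i(v)$. The expected number of earlier neighbors of $v$ in its layer and block is at most
$$k\,p_v(i,t)\,(B_i^t\psi_i)(v)/\psi_i(v)\le(1+O(\eta))\,k/(2T).$$
By Chernoff bounds, some outcome satisfies such a bound at every vertex, and we find it offline. Color each block of each layer greedily from its own palette. This uses $(1+O(\eta))d$ colors in total. ∎

## 4 A Constant-Pass Algorithm for (Δ+1)-Coloring

### 4.1 High-Level Organization

By Lemma 2.6, it suffices to almost color the input graph $G$ with $\Delta+1$ colors. Lemma 3.5 wastes $\Delta/\operatorname{polylog}n$ colors, so we must save that many elsewhere.

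Away from near-cliques, we save colors by repeating them within neighborhoods (Section 4.3). In a near-clique there may be nothing to save. There we hold back a *pool* of vertices, which lowers the degrees of the others. The pools are colored last, mostly from a reserved palette (Section 4.4). Section 4.5 puts the pieces together.

### 4.2 Near-Cliques and Sparsity

Let $\eta\le\epsilon$ be small, and let $G'$ be a model of $G$ with $\alpha=\eta$. For $|X|\le\Delta$, put $\zeta(X)=1-2e_{G'}(X)/\Delta^2$. The same quantity computed in $G$ differs by at most $\eta$.

Call $X$ *eligible* if $\zeta(X)\le\epsilon$ and $G'[X]$ has minimum degree at least $0.8\Delta$. As long as possible, choose an eligible set of least $\zeta$ that is disjoint from those already chosen.

From each chosen set $\bar K$, remove the vertices with fewer than $(1-\sqrt\epsilon)\Delta$ neighbors in $G[\bar K]$. Call what remains a *near-clique* $K$, and put $\zeta_K=\zeta(\bar K)$. Counting edges gives three facts.

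- At most $(\zeta_K+\eta)\Delta/\sqrt\epsilon$ vertices were removed from $\bar K$.
- Every vertex of $K$ has at least $(1-3\sqrt\epsilon)\Delta$ neighbors in $K$.
- At most $(\zeta_K+\eta)\Delta^2$ edges join $K$ to other near-cliques.

Define $\zeta_v=\zeta_K$ for $v\in K$, and $\zeta_v=\epsilon$ for vertices in no near-clique.

**Lemma 4.1.** *There is an absolute constant $c_1$ such that every vector $\mu\ge0$ of sum at most 1 satisfies*
$$\langle\mu,\zeta\rangle\le c_1\big(\Delta\|\mu\|^2-1+3(1-\mu^\top A_G\mu)+\eta\big).$$

*Proof.* We first show that every set $X$ of size $\Delta$ satisfies
$$\sum_{v\in X}\zeta_v=O(\zeta(X)+\eta)\Delta.\tag{3}$$
This is clear if $\zeta(X)\ge\epsilon/21$. Otherwise, delete the at most $10\zeta(X)\Delta$ vertices of degree below $0.9\Delta$ in $G'[X]$. What remains is an eligible set $X^*$ with $\zeta(X^*)\le21\zeta(X)$.

Some chosen set meets $X^*$, and the first such set $\bar K$ has $\zeta_K\le\zeta(X^*)$. The neighbors of a common vertex show that $|\bar K\cap X^*|\ge0.6\Delta$. So each vertex of $X^*\setminus\bar K$ has at least $0.4\Delta$ model edges into $\bar K$. At most $\zeta_K\Delta^2$ model edges leave $\bar K$, and thus $|X\setminus\bar K|=O(\zeta(X))\Delta$. The vertices of $\bar K$ contribute at most $\zeta_K\Delta+\sqrt\epsilon(\zeta_K+\eta)\Delta$. This proves (3).

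Now put $\nu=1-\mu^\top A_G\mu$, $\tau=\Delta\|\mu\|^2-1+2\nu$ and $y=\Delta\mu$. Let $X$ hold the $\Delta$ largest coordinates of $\mu$. Some neighborhood has mass at least $1-\nu$, so $\mu(X)\ge1-\nu$. Expanding the square gives $\|y-\mathbf 1_X\|^2\le\tau\Delta$.

Hence $y_v\ge1/2$ for all but $4\tau\Delta$ vertices of $X$. Among these vertices, at most $4\nu\Delta^2$ ordered pairs are nonadjacent in $G$. So $\zeta(X)\le8\tau+4\nu+\eta$. Finally, $y_v\zeta_v\le2\zeta_v+(y_v-1)^2$, and (3) gives $\langle\mu,\zeta\rangle=O(\tau+\nu+\eta)$. ∎

### 4.3 Turning Sparsity into Spare Colors

In this subsection, $O^*(\cdot)$ hides a power of $\log n$ whose exponent is absolute. In particular, it does not depend on $\epsilon$ or $\eta$.

**Lemma 4.2.** *There is $\Lambda=O^*(1)$, with $\Lambda\ge1$, for which the following holds. Let $(N_z)$ be $O(n)$ known sets of size at most $\Delta$, with each vertex in $O(\Delta)$ of them. We can find a set $Y$ and almost color $G[Y]$ with $\Delta/100$ colors, so that all but negligibly many $z$ satisfy*
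$$|N_z\cap Y|\ge\frac1{100}\sum_{v\in N_z}\Big(1+\frac{\zeta_v}{\Lambda}\Big)-O(\eta\Delta).$$

*Proof.* **Step 1: cells.** Choose $L$ so that $k=\Delta/2^L=\Theta((\log n/\eta)^{10})$. Let $e_1,\dots,e_L$ be a basis of $\mathbb F_2^L$, and let $e_0=0$. We use a hash function $h:V\to\mathbb F_2^L$. For $0\le\ell\le L$, we also use a value $g_\ell(v)$ that is uniform in $h(v)+\operatorname{span}(e_1,\dots,e_\ell)$.

There are $J=(L+1)^2$ *types* $(i,\ell)$, with $0\le i,\ell\le L$. Each type has $2^L$ *cells*, indexed by $\mathbb F_2^L$, and three *slots*. The slots place a *copy* of $v$ in the cells $h(v)$, $h(v)+e_i$ and $g_\ell(v)$, respectively. Two copies are adjacent if they lie in the same cell and their vertices are adjacent.

For the copy of $v$ in slot $s$, define:

- $m_s(v)$, the number of adjacent copies divided by $3k$, so that $\mathbb Em_s(v)\le1$;
- $\pi_s(v)$, the number of pairs of adjacent copies that belong to distinct, mutually nonadjacent vertices, divided by $k^2$.

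First choose $h$ by Lemma 3.1. Impose (1) over the sets $N_z$ on $\mathbb E[m_s\mid h]$, for every slot $s$. Delete the edges at the vertices set aside, and let $A$ be the remaining adjacency matrix. Lemma 4.1 still holds with $A$ in place of $A_G$.

Store the edge sets $B_i=\{uv:h(u)+h(v)=e_i\}$, and put $B=\bigcup_iB_i$. Let $d_i(v)$ be the degree of $v$ in $B_i$, and let $\delta_v=\max_i|d_i(v)/k-1|$. Call $v$ *regular* if $\delta_v\le1/(10L)$.

**Step 2: a walk.** Let $W_i$ be the transition matrix of the following move. Toss a fair coin to choose $B_0$ or $B_i$, and then go to a uniformly random neighbor in that graph. The walk dies if it starts or lands at an irregular vertex. Write $\mu_x$ for row $x$ of $W_LW_{L-1}\cdots W_0$.

Run two independent such walks from $x$ and join them into a path $v_0,\dots,v_{2L+2}$ with center $v_{L+1}=x$. Summing over $x$ gives a measure $\mathbb M$ on paths of regular vertices. For $0\le j\le2L$, let $\mathbb M_j$ be its marginal on $(v_j,v_{j+1},v_{2L+2})$, and put $\ell_j=\min(L,2L-j)$.

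Once its coin is fixed, a move has entries at most $2/k$, and row and column sums at most $1+1/L$. Moreover, the change in $h$ along either walk determines its coins for $i\ge1$. This gives three bounds.

- **(W1)** Each consecutive pair on the path has marginal $O(1/k)$, supported on $B$.
- **(W2)** $\mathbb M_j(u,v,y)=O(2^{-\ell_j}k^{-2})$, and it vanishes unless $h(y)+h(v)\in\operatorname{span}(e_1,\dots,e_{\ell_j})$.
- **(W3)** The paths with given values of $v_{2L+2}$ and $h(v_{j+1})$ have measure $O(2^{-\ell_j})$.

Let $\psi_j(u,v)$ be the mean of $A_{vy}-A_{uy}$ under $\mathbb M_j$, conditioned on $(u,v)$. One pass computes these $\tilde O(n)$ numbers. Define
$$\Psi(v)=\sum_j\ \sum_{u:\,\psi_j(u,v)>0}\ \sum_y\mathbb M_j(u,v,y)\,(A_{vy}-A_{uy}).$$
For a weight vector $w\ge0$, define
$$\mathcal E(w)=\sum_vw_v\min(\delta_v,\delta_v^2)+\frac1k\sum_{uv\in B}(\sqrt{w_u}-\sqrt{w_v})^2.$$

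The next claim says that sparsity must show up in one of four ways: low degrees, uneven degrees, uneven weights, or induced paths. Here $a^+=\max(a,0)$.

**Claim 4.3.** *For every $w\ge0$,*
$$\langle w,\zeta\rangle=O^*\big(\langle w,1-d_0/k\rangle^++\mathcal E(w)+\langle w,\Psi\rangle+\eta\,w(V)\big).$$

*Proof.* Write $\mathcal E=\mathcal E(w)$. We repeatedly use the inequality
$$a\le2a'+2(\sqrt a-\sqrt{a'})^2.\tag{4}$$
The sum of $w_v(1+\deg_B(v)/k)$ over irregular $v$ is $O^*(\mathcal E)$. By (4), so is the sum of $w_u/k$ over the edges $uv\in B$ with $v$ irregular. In particular, the mass of $w$ that dies in one move is $O^*(\mathcal E)$.

Let $\mathsf H(a,a')=\|\sqrt a-\sqrt{a'}\|$. The function $(\sqrt a-\sqrt{a'})^2$ is jointly convex and homogeneous. So it is subadditive, and substochastic maps contract $\mathsf H$.

For regular $v$, write $w_v=\sum_{j}\sum_{uv\in B_j}w_v/(2d_j(v))$, where $j$ ranges over the two outcomes $0$ and $i$ of the coin. Compare this term by term with $(wW_i)_v$. A regular neighbor $u$ contributes at most
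$$O(1/k)\big((\sqrt{w_u}-\sqrt{w_v})^2+w_u\delta_u^2+w_v\delta_v^2\big)$$
to $\mathsf H(wW_i,w)^2$. Irregular vertices were accounted for above. Hence $\mathsf H(wW_i,w)^2=O^*(\mathcal E)$.

By contraction and the triangle inequality, the vectors $w^{(i)}=wW_L\cdots W_i$ satisfy
$$\mathsf H(w^{(i)},w)^2=O^*(\mathcal E).\tag{5}$$
Together with (4), this shows that the total mass dying during the walk is $O^*(\mathcal E)$. It also shows that $\langle w,\zeta\rangle\le2\langle w^{(0)},\zeta\rangle+O^*(\mathcal E)$. Since $w^{(0)}=\sum_xw_x\mu_x$, Lemma 4.1 leaves two sums to bound.

*The sum of $w_x(\Delta\|\mu_x\|^2-1)$.* Before the last move, the walk has mass at most $2^{-L}$ on each value of $h$. The last move preserves $h$ and is uniform on $d_0$ neighbors. Let $\theta=k/d_0-1$ on regular vertices and $\theta=0$ elsewhere. Convexity of the squared norm bounds the sum by $\langle w^{(1)},\theta\rangle$. By (5),
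$$\langle w^{(1)},\theta\rangle\le\langle w,\theta\rangle+\langle w,\theta^2\rangle+2\mathsf H(w^{(1)},w)^2\le\langle w,1-d_0/k\rangle+O^*(\mathcal E).$$

*The sum of $w_x(1-\mu_x^\top A\mu_x)$.* Write $y=v_{2L+2}$. Up to twice the dying mass, this sum is $\int w_{v_{L+1}}(1-A_{v_0y})\,d\mathbb M$. By (W1),
$$\int(\sqrt{w_{v_i}}-\sqrt{w_{v_j}})^2\,d\mathbb M=O^*(\mathcal E)\quad\text{for all }i,j.$$
So, by (4), the weight on a $[0,1]$-valued integrand may be moved to any position of the path. This costs a factor of 2 and an additive $O^*(\mathcal E)$.

Move the weight to $v_0$. Since $A_{v_{2L+1}y}=1$, we have
$$1-A_{v_0y}=\sum_{j=0}^{2L}(A_{v_{j+1}y}-A_{v_jy}).$$
The measure $\mathbb M$ is Markov, so we may replace the $j$-th summand by $\psi_j(v_j,v_{j+1})$. Bound this by its positive part, and move the weight to $v_{j+1}$. The result is $O(\langle w,\Psi\rangle)+O^*(\mathcal E)$. ∎

**Step 3: choosing the $g_\ell$.** Define $\hat\Psi(v)$ like $\Psi(v)$, with each summand multiplied by $2^{\ell_j}\mathbb 1[g_{\ell_j}(y)=h(v)]$. By (W2), $\mathbb E\hat\Psi=\Psi$, and each coefficient is $O(k^{-2})$.

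The parts of $\hat\Psi$ containing $A_{vy}$ and $A_{uy}$ are sums of terms that involve only $y$. By (W3), they satisfy condition (3) of Lemma 3.1. Apply that lemma with neighborhood tests for these two parts and for every $m_s$. Also enforce the known event that, for each $(j,u,v)$, the coefficients with $g_{\ell_j}(y)=h(v)$ sum to $O(1/k)$. This event has probability $1-o(1)$ by a Chernoff bound.

Let $X$ be the set of vertices newly set aside. Delete its edges from the cells with $\ell\ge1$, and drop from $\hat\Psi$ the triples that meet $X$. These triples total $\tilde O(|X|)$ in absolute value. So all but negligibly many $z$ are *good*, meaning that
$$\sum_{v\in N_z}(m_s(v)-1)\le O(\eta\Delta)\ \text{ for all }s,\qquad\sum_{v\in N_z}(\Psi(v)-\hat\Psi(v))\le O(\eta\Delta).\tag{6}$$
Store the $\tilde O(n)$ edges inside cells. The rest of the proof is offline.

Put $\varphi(m)=\min(|m-1|,(m-1)^2)$ and $G_s(v)=\varphi(m_s(v))+\min(1,\pi_s(v))$. We claim that
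$$\min(\delta_v,\delta_v^2)+\hat\Psi(v)\le O^*\big(\max_sG_s(v)+1/k\big).\tag{7}$$
For the first summand, note that the first slot of type $(i,0)$ has $m_s=(2d_0+d_i)/(3k)$.

For the second, a positive triple with $y\ne u$ is an induced path $u,v,y$ in a cell of type $(i,\ell_j)$, where $uv\in B_i$. So $\hat\Psi(v)\le O^*(\max_s\pi_s(v)+1/k)$. This suffices if all $m_s(v)\le3$, because then $\pi_s(v)\le81$. Otherwise we use $\hat\Psi(v)\le O^*(\max_sm_s(v))$, which holds because a regular vertex has $O(k)$ neighbors in each $B_i$.

**Step 4: coloring the cells.** Each vertex independently picks one of the $3J$ slots and a uniform time in $[0,1]$. Put $D=k/J$. A vertex in slot $s$ has $m_s(v)D$ neighbors in its cell in expectation. Each cell gets its own $t=\lfloor D/100\rfloor$ colors, for a total of at most $\Delta/100$. We describe two procedures for coloring a cell.

*Procedure A.* Copies with $m_s>3$ abstain. Every other vertex of time at most $a=10^{-4}$ tries a random color, and keeps it if no neighbor tries the same one. Then, in time order, each remaining participant takes a free color if there is one. We show that, for an absolute constant $c>0$,
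$$100\Pr[v\text{ is colored}\mid s]\ge2-m_s(v)+c\,G_s(v)-O(\eta).\tag{8}$$

Write $m=m_s(v)$. If $m>3$, the right side is nonpositive for $c\le1/3$. So let $m\le3$, and define $m'\le m$ by counting only participating copies. Let $\rho$ be the number of colors kept by two neighbors of $v$, if $v$ itself makes no try.

By Chernoff bounds, except with probability $1/n$, vertex $v$ is colored whenever its time $x$ satisfies $xm'D+\eta D<t+\rho$. If $m'<1/3$, the left side of (8) is at least $3-O(\eta)$, which suffices. Otherwise it is at least $1/m'+\mathbb E\rho/D-O(\eta)$, and
$$1/m'\ge2-m+\varphi(m)/3+(m-m')/9.$$

At most $27(m-m')k^2$ of the pairs counted by $\pi_s(v)$ contain an abstaining copy. Each other pair is present and tries a common color with probability $(a/3J)^2/t$. Given this, with probability at least $0.9$ no other neighbor of the three vertices tries that color. Distinct successful pairs use distinct colors. So $\mathbb E\rho/D=\Omega(\pi_s(v)-27(m-m'))$, which proves (8).

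*Procedure B, for given weights $w$.* Divide the time of each $v$ by $\sqrt{w_v}$, and color greedily in the new order. Vertices of weight zero abstain. Let $\tilde m=\frac1{3k}\sum\sqrt{w_u/w_v}$, summed over the adjacent copies.

A vertex of original time $x$ has at most $x\tilde mD$ earlier neighbors in expectation. Hence
$$100\Pr[v\text{ is colored}\mid s]\ge(1-O(\eta))\min(100,1/\tilde m)\ge2-\tilde m-O(\eta).$$
Multiply by $w_v$ and sum, using $2\sqrt{w_uw_v}=w_u+w_v-(\sqrt{w_u}-\sqrt{w_v})^2$. Every edge of $B$ lies in a cell with $\ell=0$. So the colored set $Y$ satisfies
$$100\,\mathbb Ew(Y)\ge\mathbb E_s\langle w,2-m_s\rangle+\frac1{9Jk}\sum_{uv\in B}(\sqrt{w_u}-\sqrt{w_v})^2-O(\eta)w(V).\tag{9}$$

**Step 5: serving all sets at once.** Let $w$ be a convex combination of the indicators of good sets $N_z$, so that $w(V)\le\Delta$. One slot has $m_s=d_0/k$. Therefore (6) gives
$$\mathbb E_s\langle w,1-m_s\rangle\ge\frac{\langle w,1-d_0/k\rangle^+}{3J}-O(\eta\Delta).$$
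Run A or B with equal probability. By (6)–(9) and Claim 4.3,
$$100\,\mathbb Ew(Y)\ge w(V)+\langle w,\zeta\rangle/\Lambda-O(\eta\Delta)$$
for some $\Lambda=O^*(1)$. By the minimax theorem, a single distribution over procedures achieves the required bound in expectation for every good $z$. Let each cell draw its procedure independently from this distribution. This does not change the expectations.

It remains to bound the variance. Let $n_{z,C}$ count the copies in cell $C$ of vertices of $N_z$. The known function $\sum_{z,C}n_{z,C}^2$ has mean $\tilde O(n\Delta)$. Including it in $Z$ in Steps 1 and 3 keeps it of that order.

Each independent choice in Steps 4 and 5 affects at most $3J$ cells. Cauchy–Schwarz, applied to each component of the Hoeffding decomposition, gives $\operatorname{Var}|N_z\cap Y|\le3J\sum_Cn_{z,C}^2$. By Chebyshev's inequality, in some outcome only $\tilde O(n/\Delta)$ indices $z$ deviate by more than $\eta\Delta$. We take that outcome. ∎

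### 4.4 Coloring the Pools

We first derandomize a trial in which each pool distributes its palette by a random permutation.

**Lemma 4.4.** *Let $S_1,S_2,\dots$ be $O(n/\Delta)$ known disjoint sets, each of size between $\Delta/\operatorname{polylog}n$ and $\Delta$. Let $P_i$ be known palettes with $|P_i|\le|S_i|$ and weights $\omega_i:P_i\to[0,1]$. Let each vertex $u$ forbid to its neighbors a known set $\Phi(u)$ of polylogarithmically many colors.*

*We can assign distinct colors of $P_i$ to some vertices of $S_i$, for all $i$, so that the assignment is proper and respects the forbidden sets, apart from vertices set aside. The unassigned colors of $P_i$ have total weight at most*
$$\frac1{|S_i|}\sum_{v\in S_i}\sum_{u\in N(v)}\omega_i(\Phi(u)\cap P_i)+\frac{0.51|P_i|}{|S_i|}\sum_{j\ne i}\frac{e(S_i,S_j)}{|S_j|}+\mathrm{err}_i.$$

*Proof.* Pad each $S_i$ with dummies, by a factor $1+O(b^{-1/2})$, so that it fills a box with $O(1)$ dimensions and sides at most $b$. Write the colors of $P_i$ on distinct positions of the box.

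In stage $j$, rotate every line in direction $j$ by an independent uniform amount. The vertices end in distinct positions, and each position is marginally uniform. In a last stage, every vertex draws a rank in $[b]$.

A vertex keeps the color at its position unless a neighbor forbids it, or a neighbor in another set drew it with no larger rank. Each such conflict is a term, weighted by $\omega_i$, and the experiment is $b$-gradual. The first two summands bound the expected conflict weight in $S_i$.

Apply Lemma 3.1 with one test for each of the $2^{O(n/\Delta)}$ collections of sets. The total excess over the expectations is then negligible. So is the number of colors given to dummies. One more pass identifies the vertices that keep their colors. ∎

Unless stated otherwise, the weights are 1 and each colored vertex forbids its own color.

**Lemma 4.5.** *Let $\Delta/\operatorname{polylog}n\le r\le\Delta$. Consider $O(n/\Delta)$ known disjoint sets $U$, in which each vertex has at most $r/\lambda_0^6$ neighbors in other sets. Let $f_U$ be the number of edges from $U$ to other sets, divided by $r$. If $|U|+0.9f_U\le r$ for every $U$, we can almost color the union with $r$ colors.*

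*Proof.* Treat each $U$ as a clique, and pad it with dummies to size $r-0.9f_U$. Put $\rho=\lambda_0^{-4}$. Split the palette into parts $R_1,R_2,R_3$ of sizes $(1-4\rho)r$, $\rho r$ and $3\rho r$.

**Step 1: absorbers.** At least $r/2$ vertices of $U$ have at most $4f_U$ external neighbors. Sample them at rate $10\rho$ using Lemma 2.3, and keep exactly $4\rho r-0.9f_U$ as *absorbers*. Each absorber has $O(\rho f_U+\log n)$ neighbors among the absorbers of other sets.

**Step 2: the other vertices.** There are $|R_1|$ of these in each set. Apply Lemma 4.4 with palette $R_1$. After setting aside $\mathrm{err}_U$ vertices, at most $0.6f_U$ of them in $U$ have *failed* to get a color.

The failed vertices induce a graph of maximum degree at most $2r/\lambda_0^6$. Lemma 3.2 colors it with at most $2r/\lambda_0^5=o(|R_2|)$ colors.

**Step 3: splitting color classes.** In each $U$, fix disjoint sets $A^1_U,A^2_U$ of $\rho r$ absorbers. For a color class $c$ of failed vertices, let $b_U(c)$ be the number of external edges from $A_U^1\cup A_U^2$ to that class, divided by $\rho r$. Then $\sum_cb_U(c)\le8f_U$. We will refine the coloring, within $R_2$, so that
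$$\sum_c\min(1,b_U(c)^2)\le0.05f_U+\mathrm{err}_U.\tag{10}$$

Give each failed vertex $J$ random bits, where $J$ is a large constant. Splitting a class *at level $j$* means dividing it according to the first $j$ bits. A single vertex contributes at most $\lambda_0^{-2}$ to $b_U(c)$. So Lemma 2.3 finds bits for which, at every level $j\le J$, a class of value $b$ splits into parts of value at most $3\cdot2^{-j}b+o(1)$.

These parts contribute at most $\min(2^j,3\cdot2^{-j}b^2)+o(b)$ to (10). The minima sum to $O(b)$ over all $j$. So a uniformly random level costs $O(b/J)$ in expectation.

One pass computes all these values. Choosing levels independently for the classes, Hoeffding's inequality shows that some choice satisfies (10) for all $U$, with $\mathrm{err}_U=\Delta^{2/3}$.

**Step 4: using up $R_2$.** Apply Lemma 4.4 to the sets $A_U^1$. The palette consists of the colors of $R_2$ that are unused in $U$ and have $b_U(c)\le1$, and the weights are $b_U(c)$. The unassigned colors have total weight at most
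$$\sum_{b_U(c)\le1}b_U(c)^2+O(\rho f_U)+\mathrm{err}_U.$$

Offer these unassigned colors to $A^2_U$ in a second, unweighted trial. The number still unassigned is at most their total weight plus $O(\rho f_U)+\mathrm{err}_U$. By (10), at most $0.1f_U+\mathrm{err}_U$ colors of $R_2$ remain unused in $U$.

Failed vertices took at most $0.6f_U$ colors of $R_2$, and absorbers took the other used ones. So at most $3\rho r-0.2f_U+\mathrm{err}_U$ absorbers remain uncolored.

**Step 5: finishing.** Let $\sigma_U$ be the largest power of two not exceeding $0.2f_U+\Delta^{0.9}$. After setting aside negligibly many vertices and padding, exactly $|R_3|-\sigma_U$ absorbers remain in $U$. Each has $O(\rho\sigma_U)$ external neighbors among the remaining absorbers.

Choose disjoint palettes $R^\sigma\subseteq R_3$ of size $\sigma$, one for each value $\sigma$ that occurs. They fit because their sizes are distinct powers of two, all $o(\rho r)$. For each $\sigma$, apply Corollary 3.3 to the external edges among the remaining absorbers with $\sigma_U=\sigma$. This gives them lists inside $R^\sigma$.

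Now apply Lemma 4.4 with palettes $R_3\setminus R^{\sigma_U}$, where every absorber forbids its entire list. After setting aside $\mathrm{err}_U$ vertices, at most $O(\rho\sigma_U\log^2n)\le\sigma_U/\lambda_0^3$ vertices of $U$ are uncolored. They take distinct representatives of their lists.

These colors are otherwise unused in $U$. They do not lie in any external neighbor's list, and they were forbidden to those neighbors in the trial. So they create no conflict. ∎

### 4.5 Detailed Algorithm and Proof of Correctness

Set
$$\epsilon=\lambda_0^{-24},\qquad p=\frac{\epsilon}{1000\Lambda},\qquad\eta=p^6,\qquad r=\lfloor(0.99p-p^5)\Delta\rfloor.$$
These choices are not circular, because $\Lambda$ does not depend on $\epsilon$ or $\eta$. Reserve $r$ of the $\Delta+1$ colors. Compute the near-cliques of Section 4.2. Call $K$ *tight* if $\zeta_K\le p^4$, and *loose* otherwise. Let $V_0$ be the set of vertices in no tight near-clique.

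**Step 1: pairing non-neighbors.** For tight $K$, let $K^*\subseteq K$ consist of the vertices with at least $(1-p^2)\Delta$ neighbors in $G[\bar K]$. Then $|\bar K\setminus K^*|\le2p^2\Delta$. So each vertex of $K^*$ has at least $(1-3p^2)\Delta$ neighbors in $K^*$.

Let $a_v\le3p^2\Delta$ count the non-neighbors of $v$ in $K^*\setminus\{v\}$, and let $a_K$ be its average over $K^*$. We find $m_K=\lfloor2a_K\rfloor$ disjoint nonadjacent pairs in $K^*$ as follows.

Number the vertices modulo $|K^*|$, so that the pairs with a given sum form a matching. While fewer than $m_K$ pairs have been found, at least $a_K|K^*|/4$ non-edges avoid them. So one of these matchings contains at least $a_K/4$ such non-edges. One pass identifies it by counting, and another reads it. Eight rounds suffice.

Put $\sigma_K=\Delta+1-|K^*|+m_K=O(p^2\Delta)$. A vertex of $K^*$ with $a_v\le2a_K$ has at most $\sigma_K$ neighbors outside $K^*$.

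**Step 2: saving colors.** Compute a model of $G[V_0]$ with $\alpha=\eta$, and let $N'(z)$ denote its neighborhoods. Apply Lemma 4.2 to these neighborhoods, to the loose sets $K$, and to the sets $K^*$. List each $K$ and $K^*$ once for each of its vertices. Set aside every vertex $z$ and every near-clique for which the conclusion fails.

In each $K^*$, remove the paired vertices from $Y$. Remove further vertices, if necessary, until $|Y\cap K^*|\le\Delta/100$. Then
$$|K\setminus Y|\le0.99\Delta+O(\eta\Delta)\ \text{ for loose }K,\qquad|K^*\setminus Y|\le0.99\Delta+O(p^2\Delta)\ \text{ for tight }K.$$

**Step 3: choosing pools.** Sample each $v\in V_0\setminus Y$ with probability
$$p_v=p(1-\zeta_v/\epsilon)=p-\zeta_v/(1000\Lambda).$$
This is zero outside the loose near-cliques. In a tight $K$, at least $\Delta/3$ vertices of $K^*\setminus Y$ are unpaired and have $a_v\le2a_K$. Sample these at the rate that gives $1.007r$ of them in expectation. The sampled vertices of $K$ form its pool $S_K$.

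For $v$ in a near-clique, let $e_v\le3\sqrt\epsilon\Delta$ count its neighbors in other near-cliques. One pass computes these numbers. Lemma 2.3 ensures that $v$ has $O(pe_v+\log n)$ neighbors in other pools, which is at most $r/\lambda_0^6$. It also enforces the following known events, all of which hold with probability $1-o(1)$ by Hoeffding's inequality.

- **(a)** For tight $K$, $\ 1.005r\le|S_K|\le1.01r$.
- **(b)** For loose $K$, $\ |S_K|\le0.99p(1-\zeta_K/\epsilon)\Delta+O(\eta\Delta)$ and $\sum_{v\in S_K}e_v=O(p\zeta_K\Delta^2)$.
- **(c)** For each remaining $z\in V_0$, at most $0.99(1-p)|N'(z)|+O(\eta\Delta)$ vertices of $N'(z)$ lie outside $Y$ and the pools.

For (c), the expected count is at most $(1-p)|N'(z)\setminus Y|+\sum_{v\in N'(z)}\zeta_v/(1000\Lambda)$. The gain in Lemma 4.2 cancels the last sum.

Let $F_K$ count the edges from $S_K$ to other pools. For loose $K$, we have $F_K/r=O(p\zeta_K\Delta)$. Since $\zeta_K>p^4$ and $\epsilon=o(1)$, (b) gives
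$$|S_K|+F_K/r\le r.\tag{11}$$

**Step 4: coloring outside the pools.** Form $H$ from $G$ by deleting $Y$, the pools, and the vertices set aside for failing the tests of Step 2. Contract each pair, and replace the edges inside each $K^*$ by a complete graph. We claim that
$$\|A_H\|\le d:=0.99\Delta-r-p^5\Delta/2.$$

Replace the edges inside $V_0$ by those of the model. This changes the norm by at most $\eta\Delta$. Apply the Schur test with weight $1$ on $V_0$, weight $1/2$ on each $K^*$, and weight $3/4$ on each $K\setminus K^*$. The weighted degree of a vertex, divided by its own weight, is at most:

- $0.99(1-p)\Delta+O(\eta\Delta)$ on $V_0$, by (c) and because every edge into a tight near-clique counts at most $3/4$;
- $0.99\Delta-1.005r+O(p^2\Delta)$ on $K^*$, by (a);
- $\frac43\big(\frac12+O(\sqrt\epsilon)\big)\Delta$ on $K\setminus K^*$, since almost all neighbors lie in $K^*$.

Each bound is below $d-\eta\Delta$, which proves the claim. Lemma 3.5 now almost colors $H$ with at most $0.99\Delta-r$ colors. Together with the colors on $Y$, this fits within the unreserved palette.

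**Step 5: shrinking the tight pools.** The vertices of $K^*\setminus S_K$ use at most $|K^*|-m_K-|S_K|$ colors. So we can choose a set $P_K$ of $|S_K|+\sigma_K-r$ unreserved colors that are unused on $K^*$. By (a), $|P_K|\le0.02|S_K|$.

Apply Lemma 4.4 to the tight pools, with palettes $P_K$. At most $\sigma_K|S_K|-F_K$ edges join $S_K$ to colored vertices outside $K^*$. So the number of unassigned colors is at most
$$\sigma_K-\frac{F_K}{|S_K|}+0.011\,\frac{F_K}r+\mathrm{err}_K\le\sigma_K-0.9\,\frac{F_K}r+\mathrm{err}_K.$$
After setting aside $\mathrm{err}_K$ vertices, at most $r-0.9F_K/r$ vertices of $S_K$ are uncolored.

**Step 6: finishing.** By Step 5 and (11), the uncolored parts of all pools satisfy the hypotheses of Lemma 4.5. Almost color them with the $r$ reserved colors.

Finally, uncolor every vertex that was ever set aside. What remains is a proper partial $(\Delta+1)$-coloring with a negligible uncolored set. Lemma 2.6 completes it.

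### 4.6 Space and Pass Complexity

The algorithm makes constantly many successive subroutine calls. Each takes $O(1)$ passes and $\tilde O(n)$ space, and at most polylogarithmically many instances run in parallel. Everything is kept in memory, so known objects stay known. All polylogarithmic exponents and all constants in the negligible bounds are absolute, so the threshold $\log^cn$ of Section 2 can be fixed last. We have proved our main result.

**Theorem 1 (restated).** *There is a deterministic streaming algorithm that $(\Delta+1)$-colors every $n$-vertex graph of maximum degree $\Delta$, using $\tilde O(n)$ bits of space and $O(1)$ passes.* ∎

### 4.7 Extension: Communication Complexity

The protocol of [ACGS23] uses $O(\log\Delta\log\log\Delta)$ rounds, and Flin and Mittal [FM24] ask how much communication is needed when rounds are limited.

**Corollary 4.6.** *If the edges of a graph are split between two players, they can deterministically find a $(\Delta+1)$-coloring with $\tilde O(n)$ bits of communication in $O(1)$ rounds.*

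*Proof.* Run Theorem 1 on the first player's edges followed by the second player's edges. Each pass requires two transfers of the memory. ∎

## References

- [ABS10] S. Arora, B. Barak, D. Steurer. Subexponential algorithms for unique games and related problems. FOCS 2010.
- [ACGS23] S. Assadi, A. Chakrabarti, P. Ghosh, M. Stoeckl. Coloring in graph streams via deterministic and adversarially robust algorithms. PODS 2023. arXiv:2212.10641.
- [ACK19] S. Assadi, Y. Chen, S. Khanna. Sublinear algorithms for (Δ+1) vertex coloring. SODA 2019.
- [ACS22] S. Assadi, A. Chen, G. Sun. Deterministic graph coloring in the streaming model. STOC 2022.
- [AKM22] S. Assadi, P. Kumar, P. Mittal. Brooks' theorem in graph streams. STOC 2022.
- [AY25] S. Assadi, H. Yazdanyar. Simple sublinear algorithms for (Δ+1) vertex coloring via asymmetric palette sparsification. SOSA 2025.
- [BCEG07] A. Bagchi, A. Chaudhary, D. Eppstein, M. Goodrich. Deterministic sampling and range counting in geometric data streams. ACM Trans. Algorithms, 2007.
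- [BSS12] J. Batson, D. Spielman, N. Srivastava. Twice-Ramanujan sparsifiers. SIAM J. Comput., 2012.
- [CCZ26] S. Chechik, H. Chen, T. Zhang. Faster deterministic streaming vertex coloring. ICALP 2026. arXiv:2605.07644.
- [CDP20] A. Czumaj, P. Davies, M. Parter. Simple, deterministic, constant-round coloring in the congested clique. PODC 2020.
- [CGS22] A. Chakrabarti, P. Ghosh, M. Stoeckl. Adversarially robust coloring for graph streams. ITCS 2022.
- [FH26] M. Flin, M. Halldórsson. Beyond Brooks: (Δ−1)-coloring in semi-streaming. ICALP 2026.
- [FM24] M. Flin, P. Mittal. (Δ+1) vertex coloring in O(n) communication. arXiv:2404.19081.
- [GK21] M. Ghaffari, F. Kuhn. Deterministic distributed vertex coloring: simpler, faster, and without network decomposition. FOCS 2021.
- [HKNT22] M. Halldórsson, F. Kuhn, A. Nolin, T. Tonoyan. Near-optimal distributed degree+1 coloring. STOC 2022.
- [Lin92] N. Linial. Locality in distributed graph algorithms. SIAM J. Comput., 1992.
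- [McG14] A. McGregor. Graph stream algorithms: a survey. SIGMOD Record, 2014.
- [MR02] M. Molloy, B. Reed. *Graph Colouring and the Probabilistic Method.* Springer, 2002.
- [New91] I. Newman. Private vs. common random bits in communication complexity. Inf. Process. Lett., 1991.

## A Deferred Proofs of Technical Lemmas

**Proof of Lemma 2.1.** Consider a collection of items of total weight $W'$. Sample $s$ items in proportion to their weights, and give each weight $W'/s$. By Hoeffding's inequality and a union bound, some such sample has error $O(W'\sqrt{\log(2|\mathcal F|)/s})$ on all of $\mathcal F$. Exhaustive search finds one.

Cut the stream into blocks of $s$ items and merge them along a binary tree, reducing to $s$ items after each merge. There are $O(\log n)$ levels. Each level stores $O(s)$ items at a time and carries total weight at most $W$. ∎

**Proof of Lemma 2.2.** Every weighted $N$-vertex graph has a reweighted subgraph with $O(N/\varepsilon^2)$ edges whose Laplacian quadratic form is within a factor $1\pm\varepsilon$ of the original [BSS12]. Merge and reduce with $\varepsilon=\Theta(\alpha/\log n)$ to obtain a $(1\pm\alpha/4)$-approximation of $H$. Record the degrees as well.

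Let $H'$ be the first graph, with the same multiplicity bound and degrees, that the stored graph approximates in this sense. One exists, since $H$ qualifies. Both Laplacians have norm at most $2D$, so they differ by at most $\alpha D$ in norm. The degrees agree, so the same holds for the adjacency matrices. ∎

**Proof of Lemma 2.3.** By Chernoff bounds, with probability at least $1/2$ a random outcome lies in the given event and has $X_i\le2\mathbb EX_i+O(\mu_i\log n)$ for all $i$. There are fewer than $2^{n^3}$ streams, so some known list of $n^3$ outcomes contains such an outcome for each of them.

Apply Lemma 2.1 to each $N_i$ with polylogarithmic $s$. This estimates $\mathbb EX_i$, and $X_i$ under every listed outcome, to within $\eta|N_i|/10$. Choose a listed outcome in the event whose estimates satisfy the bounds up to this error. ∎

**Proof of Lemma 2.4.** Take $T$ independent random partitions into blocks of size $k$, each with at most one smaller block. The expected number of cycles through $j\le g$ labels is at most $(QT)^j(2k/Q)^j$. So some outcome has at most $2(2Tk)^g\le2\sqrt Q$ short cycles. Choose one label from each short cycle, and make it a singleton in every partition. ∎

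**Proof of Lemma 2.5.** Root the system at the label of the starting vertex. A walk of $\ell$ moves stays within distance $g/4$. Each move decreases the distance by at most 2. So a closed walk has at least $\ell/3$ moves that do not increase the distance. There are at most $2^\ell$ choices for the positions of these moves, and each choice has total weight at most $\beta^{\ell/3}$. ∎

**Proof of Lemma 2.6.** Let the uncolored set satisfy $|U|\le n\Delta^{-\gamma}$. Put $P=\lceil\Delta^{\gamma/20}\rceil$ and $t=\lceil\log_P(\Delta+1)\rceil=O(1)$. We describe an epoch of $O(1)$ passes that leaves $O(|U|/P)$ vertices uncolored. After $O(1)$ epochs, at most $n/\Delta$ remain. We then store their edges and finish greedily.

During an epoch, each *active* vertex $v$ has an interval $I_v$ of colors, and any two intervals are equal or disjoint. Initially all of $U$ is active and $I_v=[\Delta+1]$. Let $s_v$ be $|I_v|$ minus the number of colored neighbors whose color lies in $I_v$. Given an order on $U$, let $o_v$ count the earlier active neighbors with the same interval.

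We will make choices $\pi$, each of which is either an order or an assignment of subintervals. There are $2^{O(|U|\log n)}$ pairs consisting of a choice and a subset of $U$. Apply Lemma 2.1 with $s=n$ to the ordered adjacent pairs $(v,u)$ that can contribute to $o_v$, weighted by $1/s_v$. Their total weight will always be at most $|U|$. We obtain estimates with
$$\sum_v|\tilde o_v(\pi)-o_v(\pi)|/s_v\le|U|/P^8\quad\text{for every }\pi.$$
So, for each $\pi$, the error exceeds $s_v/P^3$ for at most $|U|/P^5$ vertices. After each choice, one pass computes the true values and deactivates the vertices that violate the stated bound.

*Choosing the order.* Initially $s_v>\deg_U(v)$. Under a random order, $o_v$ is uniform on $\{0,\dots,\deg_U(v)\}$. So some order has $o_v/s_v\le1-(4t+3)/P$ for all but $O(|U|/P)$ vertices. Using the estimates, we find one with $o_v/s_v\le1-(4t+1)/P$ for all but $O(|U|/P)$ vertices.

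*Refining the intervals.* Suppose that $s_v\ge1$ and $o_v/s_v\le\theta<1$ for all active $v$. Split each interval into at most $P$ nearly equal parts. Compute the value $s_{v,j}$ for each part $j$, using $|U|P\le n$ counters. These values sum to $s_v$. Allow $v$ only the parts with $s_{v,j}\ge s_v/P^2$, whose values sum to at least $(1-1/P)s_v$.

If the vertices chose in order with full knowledge of the graph, averaging would give each an allowed part with new ratio at most $\theta+2/P$. So some assignment has estimated ratio at most $\theta+3/P$ for all but $|U|/P^5$ vertices. Choose any such assignment. Its true ratio is at most $\theta+4/P$ for all but $2|U|/P^5$ vertices.

After $t$ refinements, each active vertex has a single color, with $s_v=1$ and $o_v<1$. No colored neighbor and no earlier active neighbor has that color. So all active vertices can be colored. ∎
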